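\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}_\Sigma}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Almost sharp Michael-Simon-Sobolev inequality]{An almost sharp Michael-Simon-Sobolev inequality in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the Michael-Simon-Sobolev inequality for $n$-dimensional submanifolds holds in every codimension with the constant $(n-\varepsilon_n)\,|B^n|^{1/n}$, where $0 \leq \varepsilon_n \leq \frac{1}{2}$ and $\varepsilon_n \to 0$ as $n \to \infty$. No constant larger than $n\,|B^n|^{1/n}$ is possible.
\end{abstract}

\maketitle

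\section{Introduction}

In this paper, we establish two isoperimetric inequalities whose constants do not depend on the codimension. Throughout, $B^n$ is the unit ball in $\R^n$, and submanifolds may be immersed.

\begin{theorem}
\label{thm.explicit}
Suppose that $n \geq 2$, that $m \geq 1$, and that $\Sigma$ is a compact $n$-dimensional submanifold of $\R^{n+m}$ with mean curvature vector $H$ and (possibly empty) boundary $\partial \Sigma$. Then
\[|\partial \Sigma| + \int_\Sigma |H| \geq n \, \big ( e^{-\frac{1}{2}} \, |B^n| \big )^{\frac{1}{n}} \, |\Sigma|^{\frac{n-1}{n}}.\]
\end{theorem}

In high dimensions, the factor $e^{-1/2}$ can be brought arbitrarily close to $1$.

\begin{theorem}
\label{thm.asymptotic}
For every $\kappa \in (0,1)$ there is an integer $n_0$ such that, for all $n \geq n_0$, all $m \geq 1$, and all $\Sigma$ as in Theorem \ref{thm.explicit},
\begin{equation}
\label{kappa.ineq}
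|\partial \Sigma| + \int_\Sigma |H| \geq n \, \big ( \kappa \, |B^n| \big )^{\frac{1}{n}} \, |\Sigma|^{\frac{n-1}{n}}.
\end{equation}
\end{theorem}

A flat ball violates (\ref{kappa.ineq}) for each $\kappa > 1$. Thus Theorem \ref{thm.asymptotic} determines even the $n$-th power of the optimal constant up to a factor $1+o(1)$, uniformly in $m$. The functional form of the two theorems is as follows.

\begin{corollary}
\label{cor.sobolev}
There are numbers $\varepsilon_n \in [0,\frac{1}{2}]$ with $\varepsilon_n \to 0$ such that
\[\int_{\partial \Sigma} f + \int_\Sigma \big ( |\nabla^\Sigma f| + f \, |H| \big ) \geq (n-\varepsilon_n) \, |B^n|^{\frac{1}{n}} \, \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}\]
for every $\Sigma$ as in Theorem \ref{thm.explicit} and every smooth function $f \geq 0$ on $\Sigma$.
\end{corollary}

The proofs rest on an estimation problem. A random point of an optimal subset $\Omega \subset \Sigma$ is observed through Gaussian noise in $\R^{n+m}$. The first variation formula limits how accurately the point can be recovered. Integrating this limitation over all noise levels bounds the entropy of the point, which is $\log |\Omega|$, from below.

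The inequality goes back to Allard \cite{Allard} and to Michael and Simon \cite{MS}, whose constants depend only on $n$ but are far from optimal; see also Castillon \cite{Castillon}. Brendle \cite{Brendle1} proved (\ref{kappa.ineq}) for $m \geq 2$ with
\[\kappa = \frac{(n+m) \, |B^{n+m}|}{m \, |B^m| \, |B^n|} = \int_0^1 (1-s^{\frac{2}{n}})^{\frac{m-2}{2}} \, ds.\]
This is also the best value that the optimal transport theorem of Brendle and Eichmair \cite[Theorem 1]{BE} gives, over all choices of the density. It equals $1$ for $m=2$. For $n,m \geq 3$ it is at most $\frac{3\pi}{16} < e^{-1/2}$, and it tends to $0$ when either $n$ or $m$ tends to infinity. Recently, the sharp value $\kappa=1$ was obtained by Han and Xu \cite{HX} for $m \leq 4$, and by Li, Wu, and Zhou \cite{LWZ} for $n=2$. Our results improve the known constants in all the remaining cases, that is, for $n \geq 3$ and $m \geq 5$. One expects $\kappa=1$ in these cases as well; we do not prove this. Related inequalities that are known to be sharp in every codimension include Almgren's inequality for area minimizers \cite{Almgren}, Brendle's logarithmic Sobolev inequality \cite{Brendle2}, and the $L^2$ inequality of Case and Mengesha \cite{CM}.

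We borrow two tools from information theory. The first is a formula of Guo, Shamai, and Verd\'u \cite{GSV}, which was used in \cite{VG} to prove the entropy power inequality. The second is the idea of optimizing the Cram\'er-Rao bound over the bias, due to Young and Westerberg \cite{YW} (see also \cite{BHE}). For other recent applications of Bayesian estimation to functional inequalities, see \cite{LZ}.

\section{Proof of Theorem \ref{thm.explicit}}

Put $N=n+m$. We write $x$ for a point of $\Sigma$ and for its position vector, and $P$ for the orthogonal projection onto $T_x \Sigma$. The differential of a map $b: \Sigma \to \R^N$, extended by zero on the normal space, is written $D^\Sigma b$, and $\dv b = \tr(P \, D^\Sigma b)$. If $b$ is defined on $\R^N$, then $D^\Sigma b = Db \, P$. Matrices carry the Hilbert-Schmidt norm unless stated otherwise.

We begin by passing to an optimal subset. Regard $\Sigma$ as a domain in a closed Riemannian manifold $\tilde{\Sigma}$ of dimension $n$. For a set $E \subset \Sigma$ of finite perimeter in $\tilde{\Sigma}$, with reduced boundary $\partial^* E$, let
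\[\mathcal{F}(E) = |\partial^* E| + \int_E |H|, \qquad \lambda(\Sigma) = \inf_{|E|>0} \mathcal{F}(E) \, |E|^{-\frac{n-1}{n}}.\]
Both theorems will follow from lower bounds for $\lambda(\Sigma)$. We may therefore assume that $\lambda(\Sigma) < n \, |B^n|^{1/n}$.

By \cite[Appendix C]{BM}, for each $c < n \, |B^n|^{1/n}$, all sets in $\tilde{\Sigma}$ of sufficiently small volume satisfy $|\partial^* E| \geq c \, |E|^{\frac{n-1}{n}}$. Hence the volumes along a minimizing sequence stay away from zero. By compactness in $BV$ and lower semicontinuity, the infimum is attained by a set $\Omega$. Define
\[\mu = \frac{1}{|\Omega|} \, \mathcal{H}^n|_\Omega, \qquad \sigma = \frac{1}{|\Omega|} \, \mathcal{H}^{n-1}|_{\partial^* \Omega} + |H| \, \mu.\]
Let $\nu$ be the outward unit conormal on $\partial^* \Omega$, and let $\nu = -H/|H|$ elsewhere. Then $|\nu|=1$ holds $\sigma$-almost everywhere, and the divergence theorem reads
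\begin{equation}
\label{div}
\int \dv b \, d\mu = \int \langle b,\nu \rangle \, d\sigma
\end{equation}
for Lipschitz maps $b: \Sigma \to \R^N$. The choice $b=x$ shows that $\mathcal{F}(\Omega)>0$. We rescale so that $\sigma(\Sigma)=n$. Then
\begin{equation}
\label{normalization}
\lambda(\Sigma) = n \, |\Omega|^{\frac{1}{n}}, \qquad |\Omega| < |B^n|,
\end{equation}
and our task is to bound $|\Omega|$ from below. We write $\|\cdot\|$ for the norm of $L^2(\mu)$.

\begin{lemma}
\label{lem.trace}
Let $\chi$ be a Lipschitz function on $\Sigma$.
\begin{itemize}
\item[(i)] There is a Borel function $\rho: \Sigma \to [0,1]$ with $\|\rho\|^2 \leq \frac{n}{n+2}$ and
\[\int \chi \, d\sigma \leq \int \big ( n \, \chi + \rho \, |\nabla^\Sigma \chi| \big ) \, d\mu.\]
\item[(ii)] We have $\inf_{c \in \R} \|\chi-c\| \leq \frac{4}{\log 2} \, \|\nabla^\Sigma \chi\|$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
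Let $v(s) = \mu(\chi<s)$ and $A(s) = |\Omega|^{-1} \, \mathcal{H}^{n-1}(\Omega \cap \{\chi=s\})$. Comparing $\Omega$ with $\Omega \cap \{\chi<s\}$ gives
\begin{equation}
\label{level}
A(s) + \sigma(\chi<s) \geq n \, v(s)^{\frac{n-1}{n}}
\end{equation}
for almost every $s$. Multiply by $v(s)^{1/n} \leq 1$ to obtain
\[\sigma(\chi \geq s) - n \, \mu(\chi \geq s) = n \, v(s) - \sigma(\chi<s) \leq v(s)^{\frac{1}{n}} \, A(s).\]
Integration in $s$ and the coarea formula give the inequality in (i) with $\rho = v(\chi)^{1/n}$. Since $\mu(v(\chi)>z) \leq 1-z$ for $z \in [0,1]$, we have $\|\rho\|^2 \leq \int_0^1 z^{2/n} \, dz = \frac{n}{n+2}$.

For (ii), add (\ref{level}) to its analogue for $\{\chi>s\}$. With $w = \min\{v,1-v\}$, we find
\[2A \geq n \, \big ( v^{\frac{n-1}{n}} + (1-v)^{\frac{n-1}{n}} - 1 \big ) \geq n \, (w^{\frac{n-1}{n}}-w) \geq w \log 2\]
almost everywhere. We conclude by Cheeger's argument. If $c$ is a median of $\chi$, then
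\[\frac{\log 2}{2} \, \|\chi-c\|^2 \leq \int_\R 2 \, |s-c| \, A(s) \, ds \leq 2 \, \|\chi-c\| \, \|\nabla^\Sigma \chi\|.\]
This gives (ii). \qed \\

We now describe the estimation problem. Let $Z$ be a random vector with finite second moment, and let $G$ be an independent standard Gaussian vector of the same dimension. For $t>0$, let $Y = Z + t^{-1/2} \, G$, let $\varphi_t$ be the density of $t^{-1/2} \, G$, and let $p_t$ be the density of $Y$. The mutual information of $Z$ and $Y$ and the minimal mean square error are
\[I_Z(t) = \E \log \frac{\varphi_t(Y-Z)}{p_t(Y)} \geq 0, \qquad M_Z(t) = \inf_a \, \E \, |Z-a(Y)|^2.\]
The infimum is taken over bounded Borel maps $a$, and it equals $\E \, |Z-\E[Z|Y]|^2$. By \cite[Theorems 1 and 2]{GSV},
\begin{equation}
\label{immse}
I_Z(t) = \frac{1}{2} \int_0^t M_Z(s) \, ds.
\end{equation}
From now on, $X \in \R^N$ is the position vector of a random point with law $\mu$, and we abbreviate $I=I_X$ and $M=M_X$.

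\begin{lemma}
\label{lem.entropy}
We have $\limsup_{t \to \infty} \big ( I(t) - \frac{n}{2} \log \frac{t}{2\pi e} \big ) \leq \log |\Omega|$.
\end{lemma}

\textbf{Proof.}
Let $f$ be a positive continuous probability density on $\Sigma$, and let $q_t = \int_\Sigma \varphi_t(\cdot-x') \, f(x') \, dx'$. Jensen's inequality gives $\E \log q_t(Y) \leq \E \log p_t(Y)$. Consequently,
\[I(t) - \frac{n}{2} \log t \leq -\int \E \log J_t(x,G) \, d\mu(x),\]
where
\[J_t(x,G) = t^{\frac{n}{2}} \int_\Sigma \exp \Big ( \sqrt{t} \, \langle G,x'-x \rangle - \frac{t}{2} \, |x'-x|^2 \Big ) \, f(x') \, dx'.\]
Restricting this integral to the intrinsic ball of radius $t^{-1/2}$ about $x$ shows that $J_t \geq c \, e^{-|G|}$ for $t \geq 1$, where $c>0$ depends only on $\Sigma$ and $f$. If $x \notin \partial \Sigma$, then rescaling by $\sqrt{t}$ in normal coordinates gives
\[\liminf_{t \to \infty} J_t(x,G) \geq f(x) \int_{T_x \Sigma} e^{\langle G,z \rangle - \frac{1}{2} |z|^2} \, dz = (2\pi)^{\frac{n}{2}} \, f(x) \, e^{\frac{1}{2} |PG|^2}.\]
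Since $\E \, |PG|^2 = n$, Fatou's lemma bounds the upper limit in the statement by $-\int \log f \, d\mu$. Now take $f$ proportional to $\phi_j+\delta$, where the functions $\phi_j: \Sigma \to [0,1]$ are continuous and converge to $1_\Omega$ almost everywhere. Let $j \to \infty$ and then $\delta \to 0$. \qed \\

Given $t>0$ and a bounded Borel map $a: \R^N \to \R^N$, we define the error and the bias of $a$ at $z \in \R^N$ by
\[y(z) = z - a(z+t^{-1/2} \, G), \qquad b(z) = \E \, y(z).\]
The map $b$ is smooth and has bounded derivative. The next lemma is the Cram\'er-Rao bound.

\begin{lemma}
\label{lem.CR}
For every $z \in \R^N$ and every $N \times N$ matrix $Q$,
\[t \, \E \, |Q \, y(z)|^2 \geq t \, |Q \, b(z)|^2 + |Q \, (Db(z) - \mathrm{id})|^2.\]
\end{lemma}

\textbf{Proof.}
Differentiating the Gaussian density gives $Db(z) - \mathrm{id} = \sqrt{t} \; \E[y(z) \, G^T]$. The claim is Bessel's inequality for the orthonormal system $1,G_1,\hdots,G_N$. \qed \\

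For $Z=X$, the optimal estimator $\E[X|Y]$ is bounded. We denote its bias by $b_t$. By Lemma \ref{lem.CR},
\begin{equation}
\label{CR}
t \, M(t) \geq t \, \|b_t\|^2 + \|D^\Sigma b_t - P\|^2.
\end{equation}
Define $g=g(t) \geq 0$ and $L(t)$ by
\[t = g \, (g+n+1), \qquad L(t) = \frac{ng}{1+g} - \frac{n}{n+2} \, \frac{g}{(1+g)^2}.\]

\begin{proposition}
\label{prop.bias}
For every $t>0$ and every smooth map $b: \Sigma \to \R^N$,
\[t \, \|b\|^2 + \|D^\Sigma b - P\|^2 \geq L(t).\]
\end{proposition}

\textbf{Proof.}
Let $\gamma = \frac{1}{1+g}$ and $A = D^\Sigma b - \gamma P$. Since $1-\gamma = g\gamma$,
\begin{equation}
\label{square}
|D^\Sigma b - P|^2 = |A|^2 - 2g\gamma \, \dv b + n \, (1-\gamma^2).
\end{equation}
The function $\chi=|b|^2$ satisfies $|\nabla^\Sigma \chi| \leq 2 \, |b| \, (\gamma+|A|)$. Hence (\ref{div}) and Lemma \ref{lem.trace} (i) yield
\begin{align*}
2\gamma \int \dv b \, d\mu
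&\leq n\gamma^2 + \int |b|^2 \, d\sigma \\
&\leq n\gamma^2 + \int \big ( n \, |b|^2 + 2\gamma\rho \, |b| + 2 \, |b| \, |A| \big ) \, d\mu.
\end{align*}
We multiply by $g$ and use $2\gamma\rho \, |b| \leq |b|^2 + \gamma^2 \rho^2$ and $2g \, |b| \, |A| \leq g^2 \, |b|^2 + |A|^2$. The result is
\[2g\gamma \int \dv b \, d\mu \leq \Big ( n + \frac{n}{n+2} \Big ) \, g\gamma^2 + t \, \|b\|^2 + \|A\|^2.\]
Combine this with (\ref{square}) and note that $1-\gamma^2-g\gamma^2 = \frac{g}{1+g}$. \qed \\

By (\ref{CR}) and Proposition \ref{prop.bias}, the surplus
\[S(t) = t \, M(t) - L(t)\]
is nonnegative.

\begin{corollary}
\label{cor.integrated}
For every $t \geq 0$,
\[I(t) + \frac{1}{2} \int_t^\infty S(s) \, \frac{ds}{s} \leq \log |\Omega| + \Phi(t),\]
where
\[\Phi(t) = \frac{n}{2} \log \frac{t+g+n+1}{2\pi e} + \frac{1}{2} \log \frac{g+n+1}{1+g} + \frac{\frac{n}{1+g} + \log(n+1)}{2 \, (n+2)}.\]
\end{corollary}

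\textbf{Proof.}
It suffices to treat $t>0$. By (\ref{immse}) and Lemma \ref{lem.entropy}, the left side is at most
\[\log |\Omega| + \frac{n}{2} \log \frac{t}{2\pi e} + \frac{1}{2} \int_t^\infty (n-L(s)) \, \frac{ds}{s}.\]
We substitute $s = r \, (r+n+1)$ and compute
\begin{align*}
\int_g^\infty \frac{n}{1+r} \, \Big ( \frac{1}{r} + \frac{1}{r+n+1} \Big ) \, dr &= n \log \frac{1+g}{g} + \log \frac{g+n+1}{1+g}, \\
\int_g^\infty \frac{r}{(1+r)^2} \, \Big ( \frac{1}{r} + \frac{1}{r+n+1} \Big ) \, dr &\leq \frac{1}{1+g} + \frac{\log(n+1)}{n}.
\end{align*}
Since $t \, \frac{1+g}{g} = t+g+n+1$, the claim follows. \qed \\

It remains to compare $\Phi(0)$ with $|B^n|$. Since $\frac{\log z - 2}{z} \leq e^{-3}$ for $z>0$,
\[\Phi(0) \leq \frac{n+1}{2} \log(n+1) - \frac{n}{2} \log(2\pi e) + \frac{1+e^{-3}}{2}.\]
The function $\psi = \Gamma'/\Gamma$ is concave, so $\psi(z+1) \geq \int_{z+1/2}^{z+3/2} \psi = \log(z+\frac{1}{2})$. Therefore $\log \Gamma(z+1) - (z+\frac{1}{2}) \, (\log(z+\frac{1}{2})-1)$ is increasing. Comparing its values at $z=\frac{n}{2}$ and $z=1$, we obtain
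\[\log |B^n| \leq \frac{n}{2} \log(2\pi e) - \frac{n+1}{2} \log(n+1) - \frac{1}{2} \, \Big ( 2 - \log \frac{27}{4} \Big ).\]
As $e^{-3} < 0.05 < 2-\log \frac{27}{4}$, it follows that $\Phi(0) + \log |B^n| \leq \frac{1}{2}$. Corollary \ref{cor.integrated} with $t=0$ now gives
\begin{equation}
\label{main.estimate}
\log \frac{|\Omega|}{|B^n|} \geq -\frac{1}{2} + \frac{1}{2} \int_0^\infty S(t) \, \frac{dt}{t}.
\end{equation}
In view of (\ref{normalization}), we have $\lambda(\Sigma) \geq n \, (e^{-1/2} \, |B^n|)^{1/n}$. Theorem \ref{thm.explicit} is proved.

\section{Proof of Theorem \ref{thm.asymptotic}}

Consider any sequence of submanifolds with $n \to \infty$, of arbitrary codimensions, such that $\lambda(\Sigma) < n \, |B^n|^{1/n}$. We keep the notation and normalization of Section 2, and all limits refer to this sequence. It suffices to show that
\begin{equation}
\label{goal}
\liminf \, \log \frac{|\Omega|}{|B^n|} \geq 0.
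\end{equation}
The bound $S \geq 0$ is wasteful for $t$ of order $n^2$ and for $t$ of order $n$. We first prove a stability statement, and then use it to recover the two losses.

Lemma \ref{lem.trace} (i), applied to $\pm\chi$, gives $|\int \chi \, d\sigma - n \int \chi \, d\mu| \leq \int |\nabla^\Sigma \chi| \, d\mu$. By the Hahn-Banach theorem, there is a measurable tangent vector field $\xi$ with $|\xi| \leq 1$ and
\begin{equation}
\label{xi}
\int \chi \, d\sigma = \int \big ( n \, \chi + \langle \xi,\nabla^\Sigma \chi \rangle \big ) \, d\mu
\end{equation}
for all Lipschitz functions $\chi$. In particular,
\begin{equation}
\label{trace.L2}
\frac{1}{n} \int \chi^2 \, d\sigma \leq \|\chi\|^2 + \frac{2}{n} \, \|\chi\| \, \|\nabla^\Sigma \chi\|.
\end{equation}
Moreover, (\ref{div}) implies
\begin{equation}
\label{div.bound}
\int \dv b \, d\mu \leq \int \big ( n \, |b| + \langle \xi,\nabla^\Sigma |b| \rangle \big ) \, d\mu.
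\end{equation}
For the flat unit ball we may take $\xi=x$. The next lemma shows that this is nearly true in general.

\begin{lemma}
\label{lem.stability}
After a translation of $\Sigma$, we have $\|\xi\| \to 1$ and $\|\xi-x\| \to 0$. Moreover, there are smooth maps $p: \Sigma \to \R^N$ with
\[\|p-\xi\| \to 0, \qquad \|D^\Sigma p - P\| \to 0, \qquad \frac{1}{n} \int |p-\nu|^2 \, d\sigma \to 0.\]
\end{lemma}

\textbf{Proof.}
By (\ref{normalization}) and (\ref{main.estimate}), $\int_0^\infty S(t) \, \frac{dt}{t} \leq 1$. We can therefore choose $t_0 \in [n^{1/4},n^{1/3}]$ and $t_1 \in [n^{9/5},n^{19/10}]$ such that $S(t_0)$ and $S(t_1)$ are at most $12/\log n$.

Let $p = b_{t_0}$ and $d = \|D^\Sigma p - P\|$. Since $L(t) \leq t$, (\ref{CR}) gives
\begin{equation}
\label{t0}
t_0 \, \|p\|^2 + d^2 \leq t_0 + o(1).
\end{equation}
We have $\|\dv p - n\| \leq \sqrt{n} \, d$ and $\| \, \nabla^\Sigma |p| \, \| \leq 1+d$. Hence (\ref{div.bound}) implies $n - \sqrt{n} \, d \leq n \, \|p\| + 1 + d$, so that
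\[\|p\|^2 \geq 2 \, \|p\| - 1 \geq 1 - 4 \, n^{-\frac{1}{2}} \, (1+d).\]
Inserting this in (\ref{t0}) gives $d^2 \leq 4 \, n^{-1/6} \, (1+d) + o(1)$. Thus $d \to 0$. From (\ref{t0}) and (\ref{trace.L2}) we obtain $\frac{1}{n} \int |p|^2 \, d\sigma \leq 1 + O(n^{-1/4})$. From (\ref{div}) we obtain $\frac{1}{n} \int \langle p,\nu \rangle \, d\sigma \geq 1 - n^{-1/2} \, d$. Therefore
\begin{equation}
\label{p.nu}
\frac{1}{n} \int |p-\nu|^2 \, d\sigma = O(n^{-\frac{1}{4}}).
\end{equation}

At $t=t_1$ we have $g = (1+o(1)) \, t_1/n$, and hence
\[n - L(t_1) \geq \frac{n}{g} - \frac{n}{g^2} = \frac{n^2}{t_1} + \frac{n \, (g+1)}{t_1} - \frac{n}{g^2} = \frac{n^2}{t_1} + 1 + o(1).\]
Let $\chi = |b_{t_1}| - n/t_1$. Using (\ref{CR}), (\ref{div.bound}), and $|\nabla^\Sigma \chi| \leq |D^\Sigma b_{t_1}|$, we find
\begin{align*}
-\frac{n^2}{t_1} - 1 + o(1)
&\geq t_1 \, \|b_{t_1}\|^2 + \|D^\Sigma b_{t_1}\|^2 - 2 \int \dv b_{t_1} \, d\mu \\
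&\geq -\frac{n^2}{t_1} + t_1 \, \|\chi\|^2 + \|\nabla^\Sigma \chi - \xi\|^2 - \|\xi\|^2.
\end{align*}
Since $\|\xi\| \leq 1$, it follows that $\|\xi\| \to 1$, $\|\nabla^\Sigma \chi - \xi\| \to 0$, and $\|\chi\| = O(n^{-9/10})$. By (\ref{trace.L2}), $\frac{1}{n} \int \chi^2 \, d\sigma = O(n^{-9/5})$.

We now subtract (\ref{div}), applied to $\chi \, p$, from (\ref{xi}):
\[\int \langle \xi-p,\nabla^\Sigma \chi \rangle \, d\mu = \int \chi \, \langle \nu-p,\nu \rangle \, d\sigma + \int \chi \, (\dv p - n) \, d\mu.\]
By (\ref{p.nu}), the first term on the right is $O(n^{1-\frac{9}{10}-\frac{1}{8}})$. The second is $O(n^{\frac{1}{2}-\frac{9}{10}})$. Both tend to zero, so $\int \langle \xi-p,\xi \rangle \, d\mu \to 0$. Since $\|p\|^2 \leq 1+o(1)$, we conclude that
\[\|p-\xi\|^2 = \|p\|^2 - \|\xi\|^2 + 2 \int \langle \xi-p,\xi \rangle \, d\mu \to 0.\]
Finally, Lemma \ref{lem.trace} (ii), applied to each component of $x-p$, provides $c \in \R^N$ with $\|x-c-p\| \leq \frac{4d}{\log 2}$. We move the origin to $c$. \qed \\

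We turn to the range where $t$ is of order $n^2$. Let $\tau$ be a real random variable with density $e^{-s}$ on $(0,\infty)$. It models $n$ times the distance from a random point of $B^n$ to the boundary.

\begin{lemma}
\label{lem.edge}
Fix $u>0$ and let $t = un^2$. Then
\[\liminf \, (t \, M(t) - n) \geq u \, M_\tau(u) - 1 - \frac{1}{u}.\]
\end{lemma}

\textbf{Proof.}
Since $u \, M_\tau(u) \leq 1$, we may assume that $t \, M(t) \leq n$. Let $a$ be the optimal estimator, with error $y$ and bias $b=b_t$. By (\ref{CR}) and (\ref{div.bound}),
\[t \, \|b\|^2 + \|D^\Sigma b\|^2 \leq 2n \, \|b\| + 2 \, \|D^\Sigma b\|.\]
Hence $\|b\| = O(n^{-1})$ and $\|D^\Sigma b\| = O(1)$. By (\ref{trace.L2}), $\frac{1}{n} \int |b|^2 \, d\sigma = O(n^{-2})$.

Let $\omega: \R^N \to \R^N$ be a smooth map with $|\omega| \leq 1$ and $\omega(x) = x/|x|$ for $|x| \geq \frac{1}{2}$, whose Lipschitz constant is bounded independently of $N$. Lemma \ref{lem.stability} implies $\| \, |x|-1 \, \| \to 0$ and $\|\omega-\xi\| \to 0$. Using (\ref{div}), (\ref{xi}), and Lemma \ref{lem.stability}, we obtain
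\begin{align*}
\int \dv b \, d\mu
&= \int \langle b,p \rangle \, d\sigma + o(1) \\
&= \int \big ( n \, \langle b,p \rangle + \langle D^\Sigma b \, \xi,p \rangle + \langle b,D^\Sigma p \, \xi \rangle \big ) \, d\mu + o(1) \\
&= \int \big ( n \, \langle b,\omega \rangle + \langle D^\Sigma b \, \omega,\omega \rangle \big ) \, d\mu + o(1).
\end{align*}
On the other hand, Lemma \ref{lem.CR} with $Q = (\mathrm{id} - \omega \, \omega^T)^{1/2}$ gives the pointwise bound
\begin{align*}
t \, \E \, |y|^2 - t \, \E \, \langle y,\omega \rangle^2
&\geq |Q \, (D^\Sigma b - P)|^2 \\
&\geq n - 1 - 2 \dv b + 2 \, \langle D^\Sigma b \, \omega,\omega \rangle.
\end{align*}
For $h,v \in \R^N$ with $|v| \leq 1$, define
\[W(h,v) = \big ( \sqrt{t} \, \langle h,v \rangle - u^{-\frac{1}{2}} \big )^2 + \sqrt{n} \, |h|^2.\]
Since $\sqrt{n} \, M(t) \to 0$, the two preceding estimates combine to
\begin{equation}
\label{edge.1}
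t \, M(t) \geq n - 1 - \frac{1}{u} + \int \E \, W(y,\omega) \, d\mu - o(1).
\end{equation}

We compare the last integral with a one-dimensional problem. Fix $K>0$, let $\ell_K(w) = K \, (1-e^{-w/K})$, and put
\begin{align*}
F(z,v) &= \int_{\R^N} \ell_K \big ( W(z-a(\theta),v) \big ) \, \varphi_t(\theta-z) \, d\theta, \\
\Theta(z,v) &= \int_0^\infty e^{-s} \, F \Big ( z-\frac{s}{n} \, v,v \Big ) \, ds.
\end{align*}
Then $0 \leq F(z,v) \leq \E \, W(y(z),v)$. Integration by parts in $s$ gives
\[\Theta + \frac{1}{n} \, \langle \nabla_z \Theta,v \rangle = F.\]
Below, $C$ depends only on $u$ and $K$. We have $|\nabla_h W| \leq Cn \sqrt{W}$ and $|\nabla_v W| \leq Cn^{3/4} \, W$. The functions $\ell_K(w)$ and $(1+w) \, \ell_K'(w)$ are bounded, and the derivative of $\varphi_t$ in any unit direction has $L^1$-norm at most $\sqrt{t}$. It follows that $|\nabla_z F| \leq Cn$ and $|\nabla_v F| \leq Cn^{3/4}$, and that the same bounds hold for $\Theta$. Applying (\ref{xi}) to the function $\Theta(x,\omega(x))$, we therefore obtain
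\begin{equation}
\label{edge.2}
\frac{1}{n} \int \Theta(x,\omega) \, d\sigma \leq \int F(x,\omega) \, d\mu + C \, \|\xi-\omega\| + Cn^{-\frac{1}{4}}.
\end{equation}

Suppose that $|v|=1$, and let $Y = z - \frac{\tau}{n} \, v + t^{-1/2} \, G$ with $\tau$ independent of $G$. Dropping the second term of $W$ shows that
\[\Theta(z,v) \geq \E \, \ell_K \big ( (\sqrt{u} \, \tau - k(Y))^2 \big ), \qquad k(Y) = \sqrt{t} \, \langle z-a(Y),v \rangle - u^{-\frac{1}{2}}.\]
The conditional law of $\tau$ given $Y$ is its conditional law given $\tau - u^{-1/2} \, \langle G,v \rangle$. Hence $\Theta(z,v) \geq m_K$, where
\[m_K = \E \, \inf_{c \in \R} \, \E \big [ \ell_K \big ( (\sqrt{u} \, \tau - c)^2 \big ) \, \big | \, \tau + u^{-\frac{1}{2}} \, G_1 \big ]\]
depends only on $u$ and $K$. Applying (\ref{xi}) to a radial cutoff function gives
\[\frac{1}{n} \, \sigma \Big ( |x|<\frac{1}{2} \Big ) \leq \mu \Big ( |x|<\frac{3}{4} \Big ) + \frac{4}{n} \to 0.\]
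Thus the left side of (\ref{edge.2}) is at least $m_K-o(1)$. By (\ref{edge.1}),
\[\liminf \, (t \, M(t) - n) \geq m_K - 1 - \frac{1}{u}.\]

Finally, let $K \to \infty$. The infimum in the definition of $m_K$ increases to the conditional variance of $\sqrt{u} \, \tau$. To see this, pass to a subsequence along which almost minimizing values of $c$ converge in $[-\infty,\infty]$, and apply Fatou's lemma. By monotone convergence, $m_K \to u \, M_\tau(u)$. \qed \\

\begin{proposition}
\label{prop.edge}
We have
\[\liminf \, \frac{1}{2} \int_{n^{3/2}}^\infty S(t) \, \frac{dt}{t} \geq 1 - \frac{1}{2} \log(2\pi).\]
\end{proposition}

\textbf{Proof.}
Define $q=q(u)>0$ by $q \, (q+1) = u$. Then $g(un^2)/n \to q$, and so $n - L(un^2) \to \frac{1}{q} = \frac{1}{u} + \frac{1}{1+q}$. By Lemma \ref{lem.edge},
\[\liminf S(un^2) \geq u \, M_\tau(u) - \frac{q}{1+q}.\]
Fix $U>0$. Since $S \geq 0$, Fatou's lemma and (\ref{immse}) show that the lower limit in the statement is at least
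\[\frac{1}{2} \int_0^U \Big ( M_\tau(u) - \frac{1}{(1+q)^2} \Big ) \, du = I_\tau(U) - \log(1+q(U)) + \frac{q(U)}{2 \, (1+q(U))}.\]
The differential entropy of $\tau$ is $1$, and adding independent noise does not decrease it. Hence $I_\tau(U) \geq 1 + \frac{1}{2} \log \frac{U}{2\pi e}$. Now let $U \to \infty$. \qed \\

For $t$ of order $n$ we use a random dilation. This is suggested by the classical fact that a Gaussian measure is a mixture of uniform measures on concentric balls. Let $R>0$ be independent of the random point, with density proportional to $r^n \, e^{-nr^2/2}$. Then $nR^2$ has the chi-square distribution with $n+1$ degrees of freedom.

\begin{proposition}
\label{prop.dilation}
Let $\eta = \|\xi-x\|$. For every $t>0$,
\[I_{RX}(t) \geq \frac{n-2\eta-\eta^2}{2} \, \log \Big ( 1 + \frac{t}{n+1} \Big ).\]
\end{proposition}

\textbf{Proof.}
Let $a$ be a bounded Borel map with bias $b$. Let $\beta = \frac{t}{t+n+1}$ and $A = Db - \mathrm{id} + \beta P$. In this proof, ambient functions and their derivatives are evaluated at $Rx$, while $P$ and $\xi$ are evaluated at $x$. Expectations and $L^2$-norms are taken in both $R$ and $x$. By Lemma \ref{lem.CR},
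\begin{align*}
t \, \E \, |y|^2
&\geq t \, \|b\|^2 + \|Db - \mathrm{id}\|^2 \\
&= t \, \|b\|^2 + \|A\|^2 + 2n\beta - n\beta^2 - 2\beta \, \E \tr(P \, Db).
\end{align*}
Let $w = \sqrt{|b|^2+\delta^2}$ with $\delta>0$. The operator norm of $Db$ is at most $1+|A|$, so $|\nabla w| \leq 1+|A|$. For fixed $R$, apply (\ref{div}) to $x \mapsto b(Rx)$ and (\ref{xi}) to $x \mapsto w(Rx)$. This gives
\begin{align*}
\E \tr(P \, Db)
&\leq \E \Big [ \frac{n}{R} \, w + \langle \xi,\nabla w \rangle \Big ] \\
&\leq \E \Big [ \frac{n}{R} \, w + \langle x,\nabla w \rangle \Big ] + \eta \, (1+\|A\|).
\end{align*}
Here $\langle x,\nabla w \rangle = \frac{\partial}{\partial R} \, w(Rx)$. After an integration by parts in $R$, the last expectation becomes $\E[nRw] \leq \sqrt{n \, (n+1)} \, \|w\|$. We let $\delta \to 0$ and minimize over the values of $\|b\|$ and $\|A\|$. The result is
\[t \, \E \, |y|^2 \geq 2n\beta - n\beta^2 \, \Big ( 1 + \frac{n+1}{t} \Big ) - 2\beta\eta - \beta^2\eta^2 \geq \beta \, (n-2\eta-\eta^2).\]
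Thus $M_{RX}(t) \geq \frac{n-2\eta-\eta^2}{t+n+1}$, and the claim follows from (\ref{immse}). \qed \\

We can now prove (\ref{goal}). Fix $T>0$, and let $t=Tn$ and $Y = RX + t^{-1/2} \, G$. Write $\mathcal{I}$ for mutual information (see \cite{CT}). The chain rule and the independence of $X$ and $R$ give
\[I_{RX}(t) = \mathcal{I}(X;Y) + \mathcal{I}(R;Y \,|\, X) \leq \mathcal{I}(X;Y \,|\, R) + \mathcal{I}(R;Y \,|\, X).\]
The first term on the right equals $\E \, I(tR^2)$. Given $X$, the variable $R$ is observed through a scalar Gaussian channel. The second term is therefore at most $\frac{1}{2} \, \E \log(1+t \, |X|^2 \operatorname{Var} R)$. We have $n \operatorname{Var} R \to \frac{1}{2}$, and Lemma \ref{lem.stability} gives $\E \, |X|^2 \to 1$ and $\eta \to 0$. By Jensen's inequality and Proposition \ref{prop.dilation},
\begin{equation}
\label{final.1}
\E \, I(tR^2) \geq \frac{n}{2} \log(1+T) - \frac{T}{2 \, (1+T)} - \frac{1}{2} \log \Big ( 1+\frac{T}{2} \Big ) - o(1).
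\end{equation}
The probability that $tR^2 \leq n^{3/2}$ tends to $1$. Hence Corollary \ref{cor.integrated} and Proposition \ref{prop.edge} imply
\begin{equation}
\label{final.2}
\log |\Omega| \geq \E \, I(tR^2) - \E \, \Phi(tR^2) + 1 - \frac{1}{2} \log(2\pi) - o(1).
\end{equation}

To estimate $\E \, \Phi(tR^2)$, observe that $g = g(tR^2)$ converges to $T$ in probability and satisfies $g \leq TR^2$. In particular, $tR^2+g+n+1 \leq (n+1) \, (1+TR^2)$. The first three moments of $R^2-1$ are $\frac{1}{n}$, $\frac{2}{n}+O(n^{-2})$, and $O(n^{-2})$. The inequality $\log(1+z) \leq z - \frac{z^2}{2} + \frac{z^3}{3}$ with $z = \frac{T}{1+T} \, (R^2-1)$ therefore gives
\[\frac{n}{2} \, \E \log(1+TR^2) \leq \frac{n}{2} \log(1+T) + \frac{T}{2 \, (1+T)^2} + o(1).\]
For the other two terms of $\Phi$ we use $\E \, \frac{1}{1+g} \to \frac{1}{1+T}$ and Jensen's inequality. Altogether,
\begin{align}
\label{final.3}
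\E \, \Phi(tR^2)
&\leq \frac{n}{2} \log \frac{n \, (1+T)}{2\pi e} + \frac{1}{2} + \frac{T}{2 \, (1+T)^2} \notag \\
&\quad + \frac{1}{2} \log \frac{n}{1+T} + \frac{1}{2 \, (1+T)} + o(1).
\end{align}
Inserting (\ref{final.1}) and (\ref{final.3}) in (\ref{final.2}), we arrive at
\[\log |\Omega| \geq \frac{n}{2} \log \frac{2\pi e}{n} - \frac{1}{2} \log(\pi n) + \frac{1}{2} \log \frac{1+T}{2+T} - \frac{T}{2 \, (1+T)^2} - o(1).\]
By Stirling's formula, the first two terms on the right add up to $\log |B^n| + o(1)$. Since $T$ can be taken arbitrarily large, (\ref{goal}) follows. Theorem \ref{thm.asymptotic} is proved.

\section{Proof of Corollary \ref{cor.sobolev}}

Let $\kappa_n$ be the largest number in $(0,1]$ such that $\lambda(\Sigma) \geq n \, (\kappa_n \, |B^n|)^{1/n}$ for all $n$-dimensional $\Sigma$ in all codimensions. Sections 2 and 3 show that $\kappa_n \geq e^{-1/2}$ and $\kappa_n \to 1$. Put $\varepsilon_n = n \, (1-\kappa_n^{1/n})$. Then $0 \leq \varepsilon_n \leq -\log \kappa_n$, so $\varepsilon_n \leq \frac{1}{2}$ and $\varepsilon_n \to 0$.

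Let $f \geq 0$ be smooth. The coarea formula, the definition of $\lambda(\Sigma)$, and Minkowski's integral inequality give
\begin{align*}
\int_{\partial \Sigma} f + \int_\Sigma \big ( |\nabla^\Sigma f| + f \, |H| \big )
&= \int_0^\infty \mathcal{F}(\{f>s\}) \, ds \\
&\geq \lambda(\Sigma) \int_0^\infty |\{f>s\}|^{\frac{n-1}{n}} \, ds \\
&\geq \lambda(\Sigma) \, \Big ( \int_\Sigma f^{\frac{n}{n-1}} \Big )^{\frac{n-1}{n}}.
\end{align*}
Since $\lambda(\Sigma) \geq (n-\varepsilon_n) \, |B^n|^{1/n}$, the corollary follows.

\end{document}
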